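\documentclass[]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\begin{document}

\title[Bounded height in positive characteristic]{The bounded height conjecture for abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the bounded height conjecture for subvarieties of abelian varieties over function fields of characteristic $p>0$, and we show that the anomalous locus is Zariski closed. In characteristic zero these are theorems of Habegger and R\'emond, which depend on Ax's theorem on analytic subgroups. We replace that theorem by a formula for the numerical dimension of a nef real class on a subvariety of an abelian variety.
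\end{abstract}

\maketitle

Let $X$ be a subvariety of a torus or an abelian variety, and remove from $X$ the anomalous subvarieties, that is, its positive dimensional intersections with cosets whose dimension is larger than expected. The bounded height conjecture of Bombieri, Masser and Zannier \cite{bmz}, first stated for tori over $\bar\Q$, says that what is left meets the union of all algebraic subgroups of codimension at least $\dim X$ in a set of bounded height. Over $\bar\Q$, it was proved by Habegger for tori and abelian varieties \cite{habT, habA}. It was extended by K\"uhne \cite{kuhne} to semiabelian varieties, and by Ge \cite{ge} to abelian schemes. In characteristic zero, the removed locus is closed by \cite{bmz} for tori and by R\'emond \cite{remond} for abelian varieties. We prove the height bound (theorem \ref{thm:height}) and the closedness (theorem \ref{thm:closed}) for every abelian variety $A$ in characteristic $p>0$. There is no hypothesis on the $p$-rank, the reduction or the isotrivial part of $A$. To our knowledge, neither statement was known. We do not treat tori or semiabelian varieties.

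Both results follow from a geometric theorem (theorem \ref{thm:ax}). If $D$ is a nef real divisor class on $A$, and $\nu_D(X)$ is the numerical dimension of its restriction to $X$, then
$$\nu_D(X)=\min_B\,\bigl(\dim \pi_B(X)+\nu_D(B)\bigr),$$
where $B$ runs over the abelian subvarieties and $\pi_B:A\to A/B$ is the projection. The content lies in the irrational classes, which arise as limits of sequences of subgroups. Over $\C$, such a class defines an analytic subgroup, and Ax's theorem \cite{ax} applies. In characteristic $p$, a version of Ax's theorem for formal subgroups was studied by Kowalski \cite{kowalski}. Its general case, along with some results on unlikely intersections, is announced in \cite{green}. However, a real class does not define a formal subgroup. Our argument uses intersection theory instead. We compare the Lefschetz pairings on $H^1(A)$ given by $A$ and by $X$, and deduce that when $\nu_D(X)<\nu_D(A)$, the class $D$ is a limit of divisors with a definite multiplicity at any given point of an alteration of $X$. A maximal subvariety along which this happens plays the role of the Zariski closure of an analytic leaf.

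\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p>0$. Varieties are irreducible, subvarieties are closed, and points are closed points. For a projective variety $V$, let $N^1(V)$ be the space of real Cartier divisors modulo numerical equivalence. We write $M\le M'$ when $M'-M$ is nef. Given a nef class $D$, an ample class $H$ and a subvariety $Y\subseteq V$, put
$$\nu_D(Y)=\max\{j\mid D^j\cdot H^{\dim Y-j}\cdot Y>0\},\qquad \delta_D(Y)=\dim Y-\nu_D(Y).$$
These do not depend on $H$, and the intersection number is positive for all $j\le \nu_D(Y)$. The restriction $D|_Y$ is big if and only if $\delta_D(Y)=0$. We will use Kodaira's lemma, that a big class is the sum of an ample and an effective class. We will also use Siu's criterion, that for nef rational classes $N,N'$ on an $n$ dimensional projective variety, $N-N'$ is big if $N^n>nN^{n-1}\cdot N'$. The proofs of these facts in \cite[\S 2.2]{laz} work in any characteristic.

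\begin{lemma}\label{lemma:nu}
Let $D$ be nef.
\begin{enumerate}
\item[(a)] If the classes $R_m$ lie in a compact subset of the ample cone, then $(mD+R_m)^{\dim Y}\cdot Y$ lies between two positive constant multiples of $m^{\nu_D(Y)}$ for all $m\ge 1$.
\item[(b)] If $Y\subseteq Z$ and $D\le D'$, then $\nu_D(Y)\le \nu_{D'}(Z)$.
\item[(c)] If $f:Y'\to Y$ is a generically finite surjective morphism of projective varieties, then $\nu_{f^*D}(Y')=\nu_D(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A product of nef classes is nonnegative on effective cycles. This gives (a), because $c_1H\le R_m\le c_2H$ with $c_i>0$, and it gives the monotonicity in $D$. By cutting $Z$ with hypersurfaces containing $Y$, we see that a multiple of $H^{\dim Z-\dim Y}\cdot Z$ is the sum of $Y$ and an effective cycle. This proves (b). For (c), let $H'$ be ample on $Y'$. For large $c$, the class $cH'-f^*H$ is nef and $cf^*H-H'$ is effective. So $\nu_{f^*D}(Y')$ can be computed with $f^*H$ in place of $H'$, and the projection formula applies.
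\end{proof}

Let $A$ be an abelian variety of dimension $g$, with an ample class $H$. We recall some facts from \cite[\S\S 16, 19--21]{mumford}. The usual map $M\mapsto \lambda_M$ identifies $N^1(A)$ with the symmetric part of $\Hom(A,A^\vee)\otimes\R$. Let $\tr$ denote one half of the trace on $H^1(A,\Q_\ell)$, $\ell\ne p$, extended linearly from $\End(A)$ to $\End(A)\otimes \R$. The form $\tr(uu^\dagger)$ is positive definite, where $\dagger$ is the Rosati involution of $H$. The set
$$\Pi=\{e\in \End(A)\otimes\R\mid e=e^\dagger=e^2\}$$
is compact, and $\tr$ maps it to $\{0,\ldots,g\}$. Every $M\in N^1(A)$ has a spectral decomposition
\begin{equation}\label{eq:spectral}
\lambda_H^{-1}\lambda_M=\sum a_ie_i
\end{equation}
where $a_i\in\R$, and the $e_i\in\Pi$ are nonzero orthogonal idempotents with sum $1$. The class $M$ is nef if and only if all $a_i\ge0$. By Riemann--Roch, $(M+\varepsilon H)^g=H^g\prod (a_i+\varepsilon)^{\tr e_i}$. Therefore, when $M$ is nef,
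\begin{equation}\label{eq:rank}
\nu_M(A)=\sum_{a_i\ne0}\tr e_i.
\end{equation}

For $e\in \Pi$, define $D_e\in N^1(A)$ by $\lambda_{D_e}=\lambda_He$. Then $0\le D_e\le H$ and $\nu_{D_e}(A)=\tr e$. An abelian subvariety $B$ determines a rational element $e_B\in\Pi$, the projector onto the orthogonal complement of $B$. Its trace is $\codim B$, and $D_{e_B}$ is the pullback of a rational class on $A/B$.

Let $u:C\to A$ be a morphism from a smooth projective curve. Let $(J,\theta)$ be the polarized Jacobian of $C$, and let $\alpha:J\to A$ be the induced homomorphism. Put
$$\kappa_u=\alpha\theta^{-1}\alpha^\vee\in \Hom(A^\vee,A).$$
This symmetric homomorphism represents the pairing on $H^1(A,\Q_\ell)$ given by cup product on $C$. For $M\in N^1(A)$, let
$$P_M=(p_1+p_2)^*M-p_1^*M-p_2^*M\in N^1(A\times A).$$

\begin{lemma}\label{lemma:weil}
For two such morphisms $u:C\to A$ and $u':C'\to A$, we have
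$$\deg u^*M=\tr(\kappa_u\lambda_M),\qquad ((u\times u')^*P_M)^2=-2\tr(\kappa_u\lambda_M\kappa_{u'}\lambda_M).$$
\end{lemma}

\begin{proof}
Both identities are polynomial in $M$, so we can assume that $M$ is integral. We use Weil's trace formulas \cite[chap VI]{lang}. A class $M'$ on $J$ has degree $\tr(\theta^{-1}\lambda_{M'})$ on $C$. A divisor on $C\times C'$ which has degree zero on both rulings, and induces $\phi:J\to J'$, has self intersection $-2\tr(\theta^{-1}\phi^\vee\theta'\phi)$. Apply these with $M'=\alpha^*M$ and $\phi=\pm(\theta')^{-1}(\alpha')^\vee\lambda_M\alpha$.
\end{proof}

A subvariety {\em generates} $A$ if it is not contained in a translate of a proper abelian subvariety. The next lemma expresses the positivity of the pairing given by a generating curve. Fix a norm on $N^1(A)$.

\begin{lemma}\label{lemma:positive}
If $u(C)$ generates $A$, there is $c>0$ such that $\deg u^*M\ge c\|M\|$ for every nef class $M$.
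\end{lemma}

\begin{proof}
By compactness, it is enough to show that a nef class $M$ with $\deg u^*M=0$ vanishes. On $A^g$ we have
$$g\sum_i p_i^*M-\Bigl(\sum_i p_i\Bigr)^*M=\sum_{i<j}(p_i-p_j)^*M\ge0.$$
Pulling back to $C^g$ gives $0\le\sigma^*M\le0$, where $\sigma:C^g\to A$ is the sum map. Since $\sigma$ is surjective, $M=0$.
\end{proof}

\section{Centres of a nef class}

In this section, $V$ is a smooth projective variety of dimension $d\ge1$, $H$ is a very ample divisor, and $D\in N^1(V)$ is nef. We call a subvariety $Z\subsetneq V$ a {\em centre} of $D$ if there are a constant $c>0$ and effective $\Q$-divisors $\Delta_n$, whose classes converge to $D$, such that $\mult_Z\Delta_n\ge c$ for all $n$. This is a form of the positivity of the Nakayama constant studied by Lehmann \cite{lehmann}.

\begin{prop}\label{prop:centre}
If $Z$ is a centre of $D$ which is maximal under inclusion, then $\delta_D(Z)\ge\delta_D(V)$.
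\end{prop}

The proof uses the following variant of the global generation theorem for test ideals of Schwede \cite{schwede} and Musta\c{t}\u{a} \cite{mustata}, which goes back to Hara and Keeler. We give a direct argument.

\begin{lemma}\label{lemma:frobenius}
Let $\Delta$ be an effective $\Q$-divisor, $G$ a divisor with $G-\Delta$ ample, and $w$ a point with $\mult_w\Delta<1$. Then there is $E\in|K_V+G+dH|$ such that $w\notin E$ and
$$\mult_zE\ge\mult_z\Delta-d-1$$
for every point $z$.
\end{lemma}

\begin{proof}
For a power $q$ of $p$, the iterated trace of Frobenius gives a map
$$T:H^0(K_V+q(G+dH))\to H^0(K_V+G+dH).$$
Let $x_1,\ldots,x_d$ be coordinates at a point, and let $\sigma$ be a local generator of $\OO(G+dH)$. Write $dx=dx_1\wedge\dots\wedge dx_d$ and $\mathbf 1=(1,\ldots,1)$. Then \cite[\S 3]{mustata}
\begin{equation}\label{eq:cartier}
T\Bigl(\sum_a c_ax^a\,\sigma^q\,dx\Bigr)=\sum_b c_{qb+(q-1)\mathbf 1}^{1/q}\,x^b\,\sigma\,dx.
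\end{equation}
In particular, $T$ takes a section vanishing to order $n$ at the point to one vanishing to order at least $n/q-d$.

Since $G-\Delta$ is ample, $K_V+qG-\lfloor q\Delta\rfloor$ is base point free for large $q$. So there is $f\in H^0(K_V+qG)$ whose divisor is the sum of $\lfloor q\Delta\rfloor$ and an effective divisor missing $w$. Choose $h_0,\ldots,h_d\in H^0(H)$ such that $h_0(w)\ne0$ and the $x_i=h_i/h_0$ are coordinates at $w$. Let $\tau$ generate $\OO(G)$ near $w$, and take $\sigma=\tau h_0^d$. The power series $f/(\tau^qdx)$ has order less than $q$, so it contains a monomial $x^a$ with all $a_i\le q-1$. Put $b_i=q-1-a_i$, and
$$f'=f\,h_0^{qd-\sum b_i}h_1^{b_1}\cdots h_d^{b_d}.$$
The coefficient of $x^{(q-1)\mathbf 1}$ in $f'/(\sigma^qdx)$ is nonzero. Hence $T(f')$ does not vanish at $w$, by \eqref{eq:cartier}. Let $E$ be its divisor.

Let $\mu$ be the largest multiplicity of the reduced support of $\Delta$ at a point. Then $f'$ vanishes at any $z$ to order at least $q\mult_z\Delta-\mu$. The required inequality follows if we take $q\ge\mu$.
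\end{proof}

\begin{proof}[Proof of proposition \ref{prop:centre}]
Let $\Delta_n$ and $c$ be as in the definition of a centre. For every subvariety $W\supsetneq Z$, we have $\mult_W\Delta_n\to0$. This is trivial for $W=V$. If it failed for some other $W$, a subsequence would show that $W$ is a centre.

For each integer $m\ge1$, approximate $mD$ by an integral class with bounded error, and add a fixed large multiple of $H$. This gives divisors $G_m$ and $M_m=K_V+G_m+dH$ such that all the classes $G_m-mD$ and $M_m-mD$ lie in one compact subset of the ample cone. In particular, $M_m$ is ample. Fix $m$ so that $b=mc-d-1$ is positive.

We claim that for every subvariety $W\supsetneq Z$, there is $E_W\in|M_m|$ with
$$W\not\subseteq E_W,\qquad \mult_ZE_W\ge b.$$
Indeed, for large $n$ the class $G_m-m\Delta_n$ is ample, and $m\Delta_n$ has multiplicity less than $1$ at a general point $w\in W$. Lemma \ref{lemma:frobenius}, with $\Delta=m\Delta_n$, gives $E_W$.

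Now we apply B\'ezout's theorem with multiplicities, as in the proof of the product theorem \cite{faltings}. Let $r=\codim Z$. For $0\le i\le r$, we construct an effective cycle $Y_i$ of codimension $i$, all of whose components contain $Z$, such that
$$\mult_ZY_i\ge b^i,\qquad M_m^{d-i}\cdot Y_i\le M_m^d.$$
Start with $Y_0=V$. If $i<r$, each component $W$ of $Y_i$ contains $Z$ strictly. To obtain $Y_{i+1}$, replace each $W$ by the cycle $E_W\cdot W$, and discard the components which do not contain $Z$. The first inequality persists because
$$\mult_Z(E_W\cdot W)\ge\mult_ZE_W\cdot\mult_ZW$$
by \cite[thms 14.7, 14.9]{matsumura} applied to $\OO_{W,Z}$. The second persists because $M_m$ is ample.

The cycle $Y_r$ is a multiple of $Z$, so
$$(mc-d-1)^r\,M_m^{d-r}\cdot Z\le M_m^d.$$
Letting $m\to\infty$ and using lemma \ref{lemma:nu}(a), we obtain $r+\nu_D(Z)\le\nu_D(V)$. This is the same as $\delta_D(Z)\ge\delta_D(V)$.
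\end{proof}

\section{Numerical dimension}

On a complex abelian variety, a nef class is a semipositive hermitian form, and $\delta_D(X)$ is the dimension of the intersection of $X$ with a general leaf of its kernel meeting $X$. Habegger \cite{habA} and R\'emond \cite{remond} control such intersections with Ax's theorem, and Gao \cite{gao} obtains a formula like the one below for the rank of the Betti map. Here is the statement in characteristic $p$.

\begin{thm}\label{thm:ax}
Let $X$ be a subvariety of an abelian variety $A$, and let $D\in N^1(A)$ be nef. Then
$$\nu_D(X)=\min_B\,\bigl(\dim\pi_B(X)+\nu_D(B)\bigr),$$
where $B$ runs over the abelian subvarieties of $A$.
\end{thm}

We begin with a calculation. Let $V$ be a smooth projective variety of dimension $d\ge1$, and let $a:V\to A$ be generically finite onto its image $X$. Let $L\in N^1(A)$ be ample, and put $v=(a^*L)^d>0$. Write $(a^*L)^{d-1}$ as a real linear combination of curves in $V$. The normalizations of these curves map to $A$, and we let $\kappa$ be the same linear combination of the associated homomorphisms $A^\vee\to A$. Thus $\kappa$ represents the Lefschetz pairing on $H^1(A)$ given by $V$ and $L$. By lemma \ref{lemma:weil},
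\begin{equation}\label{eq:kappa}
\tr(\kappa\lambda_M)=a^*M\cdot(a^*L)^{d-1}
\end{equation}
for all $M\in N^1(A)$. Define a class $\Theta_L\in N^1(A)$ by
$$\lambda_{\Theta_L}=\lambda_L-\frac dv\,\lambda_L\kappa\lambda_L.$$

\begin{lemma}\label{lemma:theta}
Let $u:C\to A$ be a morphism from a smooth projective curve. Let $N$ be the pullback of $L$ under the map $C\times V\to A$, $(t,y)\mapsto a(y)-u(t)$. Then
$$N^{d+1}=(d+1)\,v\,\deg u^*\Theta_L.$$
Consequently, $\Theta_L$ is nef.
\end{lemma}

\begin{proof}
We have $N=p_1^*u^*L+p_2^*a^*L-P$, where $P=(u\times a)^*P_L$. The three terms have K\"unneth degrees $2$, $0$ and $1$ along $C$. Only monomials of total degree $2$ along $C$ contribute to $N^{d+1}$. So lemma \ref{lemma:weil} gives
\begin{align*}
N^{d+1}&=(d+1)\,v\deg u^*L+\binom{d+1}2P^2\cdot p_2^*(a^*L)^{d-1}\\
&=(d+1)\bigl(v\tr(\kappa_u\lambda_L)-d\tr(\kappa_u\lambda_L\kappa\lambda_L)\bigr)\\
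&=(d+1)\,v\deg u^*\Theta_L.
\end{align*}
The left side is nonnegative for every $u$, because $N$ is nef.
\end{proof}

\begin{prop}\label{prop:point}
Suppose that $X$ generates $A$, and that $D\in N^1(A)$ is nef with $\nu_D(X)<\nu_D(A)$. Then every point $x\in V$ is a centre of $a^*D$.
\end{prop}

\begin{proof}
Put $L=D+\varepsilon H$. We first show that $\|\Theta_L\|$ stays bounded away from zero as $\varepsilon\to0^+$. Write $\lambda_H^{-1}\lambda_D=\sum a_ie_i$ as in \eqref{eq:spectral}. The element
$$S_\varepsilon=\lambda_L^{-1}\lambda_D\lambda_L^{-1}=\sum_{a_i\ne0}\frac{a_i}{(a_i+\varepsilon)^2}\,e_i\lambda_H^{-1}$$
remains bounded. By \eqref{eq:kappa} and the projection formula,
\begin{align*}
\tr(S_\varepsilon\lambda_{\Theta_L})&=\tr(\lambda_L^{-1}\lambda_D)-\frac dv\tr(\kappa\lambda_D)\\
&=\sum_i\frac{a_i}{a_i+\varepsilon}\tr e_i-\frac{d\,D\cdot L^{d-1}\cdot X}{L^d\cdot X}.
\end{align*}
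The sum tends to $\nu_D(A)$ by \eqref{eq:rank}. The last fraction equals $\sum j\beta_j\varepsilon^{d-j}/\sum\beta_j\varepsilon^{d-j}$, where $\beta_j=\binom djD^j\cdot H^{d-j}\cdot X$, so it tends to $\nu_D(X)$. Thus $\tr(S_\varepsilon\lambda_{\Theta_L})$ has a positive limit, which proves the assertion.

Next we choose a curve. The group $A(k)$ is generated by differences of points of $X$. Fix a prime $\ell\ne p$, and choose a finite subset of $V$, containing $x$, such that the differences of its images generate a group containing $A[\ell]$. This subset lies on an irreducible curve \cite[\S 6]{mumford}. Let $\gamma:C\to V$ be the normalization of that curve, and let $u=a\gamma$. No proper abelian subvariety contains $A[\ell]$, so $u(C)$ generates $A$.

By lemmas \ref{lemma:positive} and \ref{lemma:theta}, there is a rational $c>0$ such that $\deg u^*\Theta_{D+\varepsilon H}>c$ for all small $\varepsilon$. The degree of $u^*\Theta_L$ is continuous in $L$ by lemma \ref{lemma:theta}. Hence there are rational ample classes $L_n\to D$ with $\deg u^*\Theta_{L_n}>c$. Let $N_n$ be the corresponding classes on $C\times V$, and let $F$ be the class of a fibre over $C$. Since $N_n^d\cdot F=(a^*L_n)^d$, we have
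$$N_n^{d+1}>(d+1)\,N_n^d\cdot cF.$$
By Siu's criterion, $N_n-cF$ is the class of an effective $\Q$-divisor $E_n$.

Let $\Sigma\subset C\times V$ be the graph of $\gamma$. The difference map contracts $\Sigma$, so $E_n\cdot\Sigma=-c$. As in Vojta's method \cite{vojta}, this forces a definite multiplicity along $\Sigma$. To see this, fix a line bundle $\mathcal L$ on $C$, of degree $b>0$, such that the conormal bundle $\gamma^*\Omega_V^1$ of $\Sigma$ injects into $\mathcal L^{\oplus d}$. Choose $m>0$ so that $mE_n$ is integral, and let $j=\mult_\Sigma(mE_n)$. The leading term along $\Sigma$ of the equation of $mE_n$ is a nonzero section of
$$\operatorname{Sym}^j(\gamma^*\Omega_V^1)\otimes\OO(mE_n)|_\Sigma.$$
This sheaf injects into a sum of line bundles of degree $jb-mc$. Therefore $jb\ge mc$, that is, $\mult_\Sigma E_n\ge c/b$.

Finally, choose $t\in C$ with $\gamma(t)=x$. Let $E_n'$ be obtained from $E_n$ by deleting the component $\{t\}\times V$, if it occurs, and let $\Delta_n$ be the restriction of $E_n'$ to $\{t\}\times V$. The class of $\Delta_n$ is $a^*L_n$, which tends to $a^*D$, and
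$$\mult_x\Delta_n\ge\mult_{(t,x)}E_n'\ge\mult_\Sigma E_n'=\mult_\Sigma E_n\ge c/b.$$
So $x$ is a centre.
\end{proof}

For a subvariety $Y\subseteq A$, let $f_B(Y)=\dim Y-\dim\pi_B(Y)$. We have
\begin{equation}\label{eq:fibre}
\dim_y\,Y\cap(y+B)\ge f_B(Y)
\end{equation}
for all $y\in Y$, with equality on a dense open set. In this notation, theorem \ref{thm:ax} says that
\begin{equation}\label{eq:defect}
\delta_D(X)=\max_B\,\bigl(f_B(X)-\nu_D(B)\bigr).
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:ax}]
Given $B$, choose an abelian subvariety $B'$ such that the sum map $\sigma:B\times B'\to A$ is an isogeny. Let $X'$ be a component of $\sigma^{-1}(X)$ mapping onto $X$. Then $X'\subseteq B\times p_2(X')$ and $\dim p_2(X')=\dim\pi_B(X)$. The parallelogram law gives $\sigma^*D\le2(p_1^*D+p_2^*D)$. So lemma \ref{lemma:nu} yields
$$\nu_D(X)\le\nu_D(B)+\nu_D(p_2(X'))\le\nu_D(B)+\dim\pi_B(X).$$

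It remains to find $B$ with $f_B(X)-\nu_D(B)\ge\delta_D(X)$. The set of abelian subvarieties is countable, and it is unchanged by an extension of algebraically closed fields. So we may assume that $k$ is uncountable. We use induction on $\dim X$. If $X$ is a point, take $B=0$. In general, after translating $X$ and replacing $A$ by an abelian subvariety, we may assume that $X$ generates $A$. If $\nu_D(X)=\nu_D(A)$, take $B=A$.

Suppose then that $\nu_D(X)<\nu_D(A)$. By de Jong's theorem \cite{dejong}, there is a generically finite surjection $a:V\to X$ with $V$ smooth and projective. Since $k$ is uncountable, we can choose $y\in X$ such that $a^{-1}(y)$ is finite and
$$\dim_yX\cap(y+B)=f_B(X)$$
for all $B$. Let $x\in a^{-1}(y)$. By proposition \ref{prop:point}, $x$ is a centre of $a^*D$. Let $Z\subsetneq V$ be a maximal centre containing it, and let $Y=a(Z)$. Then $y\in Y\subsetneq X$, and $Z\to Y$ is generically finite. Proposition \ref{prop:centre} and lemma \ref{lemma:nu}(c) give $\delta_D(Y)\ge\delta_D(X)$. By induction, there is a $B$ with $f_B(Y)-\nu_D(B)\ge\delta_D(Y)$. This $B$ also works for $X$, because \eqref{eq:fibre} gives
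$$f_B(X)=\dim_yX\cap(y+B)\ge\dim_yY\cap(y+B)\ge f_B(Y).$$
\end{proof}

\begin{cor}
If $A$ is simple, then $\nu_D(X)=\min(\dim X,\nu_D(A))$.
\end{cor}

\begin{proof}
The only choices are $B=0$ and $B=A$.
\end{proof}

\section{Anomalous subvarieties}

Fix an integer $s\ge0$. A subvariety $Y\subseteq A$ is {\em $s$-anomalous} if it lies in a translate of an abelian subvariety $B$ with
$$\dim Y>\max(0,s-\codim B).$$
We then say that $Y$ is associated with $B$. Let $X^{(s)}$ be the union of the $s$-anomalous subvarieties of $X$. It is the union, over all $B$, of the closed sets
$$X_B=\{x\in X\mid \dim_xX\cap(x+B)>\max(0,s-\codim B)\}.$$
When $s=\dim X$, the complement of $X^{(s)}$ is denoted by $X^{oa}$.

In characteristic zero, the maximal anomalous subvarieties are accounted for by finitely many subgroups, and this implies that $X^{(s)}$ is closed \cite{bmz, remond}. Frobenius destroys this finiteness. Let $C$ be a curve of genus at least $2$ over $\F_p$, embedded in its Jacobian $J$ by a rational point. The graphs of the powers of Frobenius are maximal $2$-anomalous subvarieties of $C\times C\subset J\times J$, and they generate infinitely many different abelian subvarieties. Nevertheless, finitely many subgroups always suffice to describe the union.

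\begin{thm}\label{thm:closed}
For every subvariety $X\subseteq A$, there are finitely many abelian subvarieties $B_1,\ldots,B_n$ such that $X^{(s)}=X_{B_1}\cup\dots\cup X_{B_n}$. In particular, $X^{(s)}$ is Zariski closed.
\end{thm}

Theorem \ref{thm:ax} enters here, and in the next section, through the following lemma.

\begin{lemma}\label{lemma:defect}
Suppose that $X\ne X_B$ for all $B$. Then for every $e\in\Pi$,
$$\delta_{D_e}(X)\le\max(0,s-\tr e).$$
\end{lemma}

\begin{proof}
By \eqref{eq:defect}, $\delta_{D_e}(X)=f_B(X)-\nu_{D_e}(B)$ for some $B$. If $f_B(X)=0$, we are done. Otherwise, the hypothesis and \eqref{eq:fibre} give $f_B(X)\le s-\codim B$. Theorem \ref{thm:ax}, applied to $A$ itself, gives $\tr e\le\codim B+\nu_{D_e}(B)$. Combining these, we get $\delta_{D_e}(X)\le s-\tr e$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:closed}]
Let $Z$ be an irreducible component of the closure of $X^{(s)}$. It is enough to show that $Z=Z_B$ for some $B$, since $Z_B\subseteq X_B\subseteq X^{(s)}$. Suppose that there is no such $B$.

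An $s$-anomalous subvariety of $X$, through a point of $Z$ lying on no other component, is contained in $Z$. So the $s$-anomalous subvarieties of $Z$ have dense union. For some $t$, the same is true of those associated with abelian subvarieties of codimension $t$. Put $r=\max(0,s-t)$ and $d=\dim Z$. Then $d>r$.

We can assume that $H$ is very ample. Choose $r+1$ general sections of $H|_Z$, and let $Z'\subseteq Z\times\PP^r$ be the closure of the graph of the rational map that they define. Let $\rho:Z'\to Z$ be the projection, and let $F$ be the pullback of the hyperplane class of $\PP^r$. (When $r=0$, we have $Z'=Z$ and $F=0$.) The base locus has codimension $r+1$, so $\rho_*(F^r)=H^r\cdot Z$. If $e\in\Pi$ has trace $t$, then lemma \ref{lemma:defect} shows that
$$(\rho^*D_e+F)^d\ge D_e^{d-r}\cdot H^r\cdot Z>0.$$
So the nef class $\rho^*D_e+F$ is big. Choose an effective real Cartier divisor $E_e$ such that $\rho^*D_e+F-E_e$ is ample. Then $\rho^*D_{e'}+F-E_e$ is ample for all $e'$ near $e$. The elements of $\Pi$ of trace $t$ form a compact set. Hence there is a proper closed subset $T\subset Z'$ such that, for all such $e$, the class $\rho^*D_e+F$ is big on every subvariety not contained in $T$.

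Choose an $s$-anomalous $Y\subseteq Z$, associated with some $B$ of codimension $t$, which is not contained in the union of $\rho(T)$ and the base locus. Let $Y'$ be its strict transform, and take $e=e_B$. Since $D_e|_Y=0$, the class $F|_{Y'}$ is big. This is impossible, because $F$ comes from $\PP^r$ and $\dim Y'>r$.
\end{proof}

\begin{cor}
The set $X^{oa}$ is open. It is nonempty if and only if $\dim\pi_B(X)=\min(\dim X,\codim B)$ for every abelian subvariety $B$.
\end{cor}

\begin{proof}
Take $s=\dim X$. By the theorem and the irreducibility of $X$, the set $X^{oa}$ is empty exactly when $X=X_B$ for some $B$. This means that $f_B(X)>\max(0,\dim X-\codim B)$.
\end{proof}

\section{Bounded height}

Now let $k=\bar K$, where $K$ is a field of characteristic $p$ with a product formula \cite[\S 1.4]{bg}. The main example is the function field of a curve over an arbitrary field of characteristic $p$. Let $\hat h$ be the N\'eron--Tate height on $A(k)$ attached to a symmetric ample line bundle, whose class we take as $H$. Let $A^{[s]}\subseteq A(k)$ be the union of all algebraic subgroups of codimension at least $s$. Habegger's theorem \cite{habA} allows a cone around this set, and so does ours. Put
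$$\mathcal C(s,\varepsilon)=\{y+z\mid y\in A^{[s]},\ z\in A(k),\ \hat h(z)\le\varepsilon\max(1,\hat h(y))\}.$$

\begin{thm}\label{thm:height}
For every subvariety $X\subseteq A$ and every $s\ge0$, there is $\varepsilon>0$ such that $\hat h$ is bounded on $(X\setminus X^{(s)})\cap\mathcal C(s,\varepsilon)$. In particular, $\hat h$ is bounded on $X^{oa}\cap A^{[\dim X]}$.
\end{thm}

With lemma \ref{lemma:defect} in hand, we can follow Habegger's compactness argument. Recall from \cite[chap 9]{bg} that each $M\in N^1(A)$ has a quadratic canonical height $\hat h_M$ on $A(k)$. It is linear in $M$, it is compatible with homomorphisms, and it is nonnegative when $M$ is nef. If $M$ is rational and $M|_X$ is big, then $\hat h_M$ is bounded below on a dense open subset of $X$. Indeed, a multiple of $M$ is the class of a symmetric line bundle whose restriction to $X$ has a nonzero section.

\begin{prop}\label{prop:inequality}
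There are $c,c'>0$ such that
$$\hat h_{D_e}(x)\ge c\,\hat h(x)-c'$$
for all $x\in X\setminus X^{(s)}$ and all $e\in\Pi$ with $\tr e\ge s$.
\end{prop}

\begin{proof}
We use induction on $\dim X$. We can assume that $\dim X>0$ and $X\ne X^{(s)}$. Let $e\in\Pi$ have trace at least $s$. By lemma \ref{lemma:defect}, $D_e|_X$ is big. Choose $c_e>0$ small, and a rational class $M$ close to $D_e-2c_eH$, so that $M|_X$ is big and $D_e-M-c_eH$ is ample on $A$. For all $e'$ in a neighbourhood of $e$, the class $D_{e'}-M-c_eH$ is still ample, and therefore
$$\hat h_{D_{e'}}\ge c_e\hat h+\hat h_M.$$
The last term is bounded below on a dense open subset of $X$, independently of $e'$. Finitely many of these neighbourhoods cover $\{e\in\Pi\mid\tr e\ge s\}$. This proves the inequality on a dense open set $U\subseteq X$. Each component $X'$ of $X\setminus U$ satisfies $(X')^{(s)}\subseteq X^{(s)}$, so the induction hypothesis takes care of the remaining points.
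\end{proof}

\begin{proof}[Proof of theorem \ref{thm:height}]
Let $c,c'$ be as in the proposition, and let $\varepsilon=\min(1/4,c/8)$. Suppose that $x=y+z\in X\setminus X^{(s)}$, with $y,z$ as in the definition of $\mathcal C(s,\varepsilon)$. From $\hat h(y)\le2\hat h(x)+2\hat h(z)$, we obtain
$$\hat h(z)\le2\varepsilon+4\varepsilon\hat h(x).$$
A positive multiple of $y$ lies in an abelian subvariety $B$ of codimension at least $s$. Let $e=e_B$. The class $D_e$ comes from $A/B$, where $y$ is torsion, and $D_e\le H$. Therefore
$$c\,\hat h(x)-c'\le\hat h_{D_e}(x)=\hat h_{D_e}(z)\le\hat h(z)\le\frac12+\frac c2\,\hat h(x).$$
It follows that $\hat h(x)\le(2c'+1)/c$.
\end{proof}

\begin{cor}
Suppose that $K$ is a finite extension of $\F_p(t)$, and that $A$ and $X$ are defined over $K$. Then for every $n$, the set $X^{oa}\cap A^{[\dim X]}$ contains only finitely many points of degree at most $n$ over $K$.
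\end{cor}

\begin{proof}
Combine the theorem with Northcott's property for global fields.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ax} J. Ax, {\em Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972).

\bibitem{bg} E. Bombieri, W. Gubler, {\em Heights in Diophantine geometry}, Cambridge Univ. Press (2006).

\bibitem{bmz} E. Bombieri, D. Masser, U. Zannier, {\em Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. (2007).

\bibitem{faltings} G. Faltings, {\em Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).

\bibitem{green} {\em From Ax--Schanuel to green fields in positive characteristic}, preprint, arXiv:2612.38613.

\bibitem{gao} Z. Gao, {\em Generic rank of Betti map and unlikely intersections}, Compos. Math. 156 (2020).

\bibitem{ge} T. Ge, {\em Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

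\bibitem{habA} P. Habegger, {\em Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. 176 (2009).

\bibitem{habT} P. Habegger, {\em On the bounded height conjecture}, Int. Math. Res. Not. (2009).

\bibitem{dejong} A. J. de Jong, {\em Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem{kowalski} P. Kowalski, {\em Ax--Schanuel condition in arbitrary characteristic}, arXiv:1402.1951.

\bibitem{kuhne} L. K\"uhne, {\em The bounded height conjecture for semiabelian varieties}, Compos. Math. 156 (2020).

\bibitem{lang} S. Lang, {\em Abelian varieties}, Interscience (1959).

\bibitem{laz} R. Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer (2004).

\bibitem{lehmann} B. Lehmann, {\em Comparing numerical dimensions}, Algebra Number Theory 7 (2013).

\bibitem{matsumura} H. Matsumura, {\em Commutative ring theory}, Cambridge Univ. Press (1986).

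\bibitem{mumford} D. Mumford, {\em Abelian varieties}, Oxford Univ. Press (1970).

\bibitem{mustata} M. Musta\c{t}\u{a}, {\em The non-nef locus in positive characteristic}, arXiv:1109.3825.

\bibitem{remond} G. R\'emond, {\em Intersection de sous-groupes et de sous-vari\'et\'es III}, Comment. Math. Helv. 84 (2009).

\bibitem{schwede} K. Schwede, {\em A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. 696 (2014).

\bibitem{vojta} P. Vojta, {\em Mordell's conjecture over function fields}, Invent. Math. 98 (1989).

\end{thebibliography}

\end{document}
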